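\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lem}[propo]{Lemma}
\newtheorem{remark}[propo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}

\begin{document}

\title[Endpoint estimates without radial symmetry]{Endpoint estimates for the generalized spherical maximal operator without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of $L^p$-boundedness of Stein's generalized spherical maximal operator, confirming a conjecture of Nowak, Roncal and Szarek. We extend their power weighted theorem to non-radial functions, except for one value of the weight exponent, and we obtain the endpoint local smoothing estimate for the wave equation. In the plane only published results are used. In higher dimensions the full range relies on two recent preprints.
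\end{abstract}

\maketitle

\section{Introduction and main results}

Let $n\ge2$ and $\beta>(1-n)/2$. Stein's spherical means of order $\beta$ in $\R^n$ are
$$
M_t^\beta f=m_\beta(t|D|)f,\qquad m_\beta(s)=2^{\beta+n/2-1}\Gamma(\beta+n/2)\frac{J_{\beta+n/2-1}(s)}{s^{\beta+n/2-1}},
$$
and we study $M^\beta_*f=\sup_{t>0}|M_t^\beta f|$. Nowak, Roncal and Szarek \cite[Theorem A]{NRS} determined its power weighted bounds on radial functions. In integer dimensions their theorem says that $M_*^\beta$ is bounded on the radial part of $L^p(|x|^\gamma dx)$ exactly when $p>1$, $1/p<\beta+(n-1)/2$ and
\begin{equation}\label{R}
\gamma>-n,\qquad \gamma\ge 1-n-\beta p,\qquad \gamma<\big(n-1+(\beta\wedge1)\big)p-n .
\end{equation}
For $\gamma=0$ these conditions become
\begin{equation}\label{U}
p>1,\qquad \beta>1-n+\frac np,\qquad \beta>\frac1p+\frac{1-n}2,\qquad \beta\ge\frac{1-n}p ,
\end{equation}
and \cite[Conjecture 1.7]{NRS} predicts that \eqref{U} is the right answer for all functions. Our aim is to remove the radial hypothesis. Put $p_n=2n/(n-1)$. The main results are as follows; their dependence on earlier work is specified right after the statements.

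\begin{bigthm}\label{A}
Let $1\le p<\infty$. Then $M_*^\beta$ is bounded on $L^p(\R^n)$ if and only if \eqref{U} holds. In particular, it is bounded when $p>p_n$ and $\beta=(1-n)/p$.
\end{bigthm}

\begin{bigthm}\label{B}
Let $1\le p<\infty$, $\gamma_*=(n-1+2\beta)p-2$ and $\gamma\neq\gamma_*$. Then $M_*^\beta$ is bounded on $L^p(\R^n,|x|^\gamma dx)$ if and only if \eqref{R} and \eqref{U} hold and $\gamma<\gamma_*$.
\end{bigthm}

\begin{bigthm}\label{C}
Let $p_n<p<\infty$ and $s=\frac{n-1}2-\frac np$. Then
$$
\|e^{it|D|}f\|_{L^p(\R^n\times[1,2])}\lesssim\|(1-\Delta)^{s/2}f\|_{L^p(\R^n)}.
$$
\end{bigthm}

We use two estimates with $\eps$-loss at the exponent $p_n$: local smoothing, and the reverse square function estimate for the cone. They are stated in Section \ref{sec:aux}. For $n=2$ both are due to Guth, Wang and Zhang \cite{GWZ}. For $n\ge3$ the first is \cite[Theorem 1.2]{OAI} (see also \cite{Wa}), and the second is \cite[Theorem 1]{Te}, where it is deduced from statements in \cite{OAI}. These are unrefereed preprints, and for $n\ge3$ Theorems \ref{A}--\ref{C} are conditional on them. Independently of these preprints, decoupling \cite{BD} gives the positive part of Theorem \ref{A}, and Theorem \ref{C}, for all $n$ and $p>2(n+1)/(n-1)$.

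The sufficiency of \eqref{U} for $p\le2$ is due to Stein \cite{St}. For $p>2$, local smoothing gives it when $\beta>(1-n)/p$; see \cite{MYZ} and \cite[Proposition 4.1]{LSSY}. What is new in Theorem \ref{A} is the line $\beta=(1-n)/p$, where no loss can be afforded; the survey \cite{Ro} describes such endpoint cases as open. Theorem \ref{C} was proved by Heo, Nazarov and Seeger \cite{HNS} for $n\ge4$ and $p>2(n-1)/(n-3)$. As far as we know, no case of it was available for $n=2,3$, cf.\ \cite[Section 1]{GHLW}. For $\beta=0$, Theorem \ref{B} is due to Duoandikoetxea and Vega \cite{DV} and, at $\gamma=1-n$, to Lee \cite{Lee}.

The condition $\gamma\le\gamma_*$ has no radial counterpart. Its strict form follows from \eqref{R} and \eqref{U} if $\gamma\le0$ or $\beta p\ge2-n$, and then Theorem \ref{B} is a complete characterization. We do not decide the case $\gamma=\gamma_*$, $\beta p<2-n$.

The core of the paper is an $\eps$-removal argument. The set where a wave nearly attains its maximal size is essentially one-dimensional, as in the density decomposition of \cite{HNS}. We bound its part in a small cube by the energy of the wave packets through that part, with a loss depending only on the height of the wave. We then show that different cubes use essentially different packets. In the plane this requires a power saving over Wolff's $N^{3/2}$ bound for tangencies of circles \cite{Wo}, when the tangency directions on each circle are spread out. Maldague and Ortiz \cite{MO} obtained such a saving for well-spaced circles. We need it for arbitrary families, and prove it by an entropy argument. The argument uses a conditional independence device in the spirit of Katz and Tao \cite{KT}, and Kaufman's method for projections \cite{Ka}.

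\medskip\noindent\textbf{Structure of the paper.} Section \ref{sec:aux} states the auxiliary results. Sections \ref{sec:AC} and \ref{sec:B} contain the sufficiency proofs, and Section \ref{sec:nec} the necessity proofs. The auxiliary results are proved in Sections \ref{sec:level} and \ref{sec:tan}.

\medskip\noindent\textbf{Notation.} We write $U(t)=e^{it|D|}$. A radial $\varphi\in C_c^\infty(\R^n\setminus\{0\})$, equal to $1$ for $1/4\le|\xi|\le4$, is fixed. For $d\ge1$, $\Theta_d$ is a maximal $d^{-1/2}$-separated subset of $S^{n-1}$. A subset of $\R^{n+1}$ is \emph{separated} if it has at most one point in each unit lattice cube. In decay estimates $N$ is arbitrarily large. Maximal inequalities are understood as a priori bounds for smooth, rapidly decaying functions.

\section{Auxiliary results}\label{sec:aux}

Let $g$ have spectrum in a fixed annulus $\{|\xi|\simeq1\}$. For $\theta\in\Theta_d$, let $F_\theta$ have spectrum in
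$$
\big\{(\xi,\tau):|\xi|\simeq1,\ |\xi/|\xi|-\theta|\lesssim d^{-1/2},\ |\tau-|\xi||\lesssim1/d\big\}.
$$
Consider the following estimates, for all $\eps>0$ and $R,d\ge1$:
\begin{align}
\|U(t)g\|_{L^q(\R^n\times[-R,R])}&\lesssim_\eps R^{(n-1)(1/2-1/q)+\eps}\|g\|_q,\label{LS}\\
\Big\|\sum F_\theta\Big\|_q&\lesssim_\eps d^{\eps}\Big\|\Big(\sum|F_\theta|^2\Big)^{1/2}\Big\|_q,\label{SF}\\
\Big\|\sum F_\theta\Big\|_q&\lesssim_\eps d^{\eps}\Big(\sum\|F_\theta\|_q^2\Big)^{1/2}.\label{D}
\end{align}
For $q=p_n$, \eqref{LS} and \eqref{SF} are the results of \cite{GWZ,OAI,Te} quoted above. For $q=2(n+1)/(n-1)$, \eqref{D} and its consequence \eqref{LS} are due to Bourgain and Demeter \cite{BD}. We call these two values of $q$ \emph{admissible}, and for each we use only the corresponding pair of estimates. We also need the standard bound for the kernel of $U(t)\varphi(D)$,
\begin{equation}\label{ker}
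|U(t)\check\varphi(x)|\lesssim|t|^{-(n-1)/2}\big(1+\big||x|-|t|\big|\big)^{-N},\qquad|t|\ge1 .
\end{equation}

\begin{propo}\label{level}
Let $q$ be admissible, $\eps>0$, $0<\alpha\le1$, and let $f\in L^2$ satisfy $|f|\le1$. Suppose that $E\subset\R^n\times[1,\infty)$ is separated and $|U(t)\varphi(D)f(x)|>\alpha t^{(n-1)/2}$ for $(x,t)\in E$. Then
\begin{itemize}
\item[(a)] $\#(E\cap Q)\lesssim\alpha^{-q}d^{3/2}$ for every cube $Q\subset\{R\le t\le2R\}$ of side $d\ge1$;
\item[(b)] $\sum_{(x,t)\in E}t^{n-1}\lesssim_\eps\alpha^{-q-\eps}\|f\|_2^2$.
\end{itemize}
\end{propo}

The point of (b) is that the loss involves $\alpha$ but not $t$. Its geometric ingredient is the following. Fix $C_0>0$. For $z=(x,t)$, $t\ge1$, and $0<r<1$ let
$$
\Lambda_z=\Big\{(y,\omega)\in B(0,C_0)\times S^{n-1}:\big||y-x|-t\big|\le r^2,\ \Big|\omega-\frac{y-x}{|y-x|}\Big|\le r\Big\}.
$$

\begin{lem}\label{tan}
There is an absolute $c_0>0$ with the following property. Let $A,B\subset\{t\ge1\}$ be finite, with $\#A\le r^{-2-c_0}$. Let $X$ be the union of the sets $\Lambda_z\cap\Lambda_{z'}$ over $z\in A$, $z'\in B$ with $|1/t-1/t'|\ge r^{c_0}$. Then $|X|\lesssim r^{n+1+c_0}(\#A+\#B)$.
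\end{lem}

\section{Proof of Theorem \ref{A}, sufficiency part, and of Theorem \ref{C}}\label{sec:AC}

Write $S_k=\R^n\times[2^k,2^{k+1})$.

\begin{propo}\label{sum}
Let $q$ be admissible, $q<p<\infty$ and $\varkappa\in\{n,n+1\}$. Let $\nu$ be a measure on $\R^n\times(0,\infty)$ with $\nu(I)\le\ell^\varkappa2^{k(n-\varkappa)}$ for all dyadic cubes $I\subset S_k$ of side $\ell$. Put
$$
G(x,t)=\sum_{l:\,2^lt\ge1}(2^lt)^{-\frac{n-1}2+\frac{\varkappa-1}p}\big|U(t)\varphi(2^{-l}D)g_l(x)\big|.
$$
Then $\|G\|_{L^p(\nu)}\lesssim(\sum_l\|g_l\|_p^p)^{1/p}$. If $\nu$ is carried by $S_0$ and each $g_l$ is supported in a ball of radius $\rho\lesssim1$, the bound improves by the factor $\rho^{(n-1)(1-q/p)-\eps}$, for any $\eps>0$.
\end{propo}

\begin{proof}
Fix $q_1\in(q,p)$ and an integer $s>p$. Let $\Omega_{l,m}=\{2^{m-1}<|g_l|\le2^m\}$. By \eqref{ker},
$$
w_{l,m}:=(2^lt)^{-(n-1)/2}\big|U(t)\varphi(2^{-l}D)(\ind_{\Omega_{l,m}}g_l)\big|\le C2^m,\qquad 2^lt\ge1 .
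$$
For $i\ge0$ and $k\ge-l$, let $\mathcal I(i,k,l,m)$ consist of the dyadic cubes $I\subset S_k$ of side $2^{-l}$ with $C2^{m-i-1}<\sup_Iw_{l,m}\le C2^{m-i}$. After a dilation, Proposition \ref{level} shows that a dyadic cube in $S_k$ of side $2^{j-l}$ contains $O(2^{iq+3j/2})$ of them, and that
\begin{equation}\label{cnt}
\sum_k2^{(k+l)(n-1)-ln}\,\#\mathcal I(i,k,l,m)\lesssim2^{iq_1}|\Omega_{l,m}|.
\end{equation}
Fix $i,k$. For $h\in\Z$ let $\mathcal I_{h,l}=\mathcal I(i,k,l,m)$ with $m=h-\lceil(k+l)(\varkappa-1)/p\rceil$, and let $E_{h,l}$ be the union of these cubes. Put $V_h=\sum_{l\ge-k}\ind_{E_{h,l}}$, and define $G_i=\sum_h2^hV_h$ on $S_k$. Then $G\lesssim\sum_i2^{-i}G_i$.

For $l'\ge l$ we have
$$
\nu(E_{h,l}\cap E_{h,l'})\lesssim2^{-l\varkappa+k(n-\varkappa)}\,\#\mathcal I_{h,l}\,\min\big(1,2^{iq-(\varkappa-3/2)(l'-l)}\big).
$$
Expand $V_h^s$ and keep only the factors with the smallest and the largest index $l$. Since $\varkappa\ge2$, we get
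$$
\int V_h^s\,d\nu\lesssim(1+i)^{s+1}\sum_l2^{-l\varkappa+k(n-\varkappa)}\,\#\mathcal I_{h,l}.
$$
Next, let $\Sigma=\sum_h2^{hp}V_h^s$. Then $V_h\le(2^{-hp}\Sigma)^{1/s}$, and the integer $V_h$ vanishes unless $2^{hp}\le\Sigma$. Summing a geometric series gives $G_i^p\lesssim\Sigma$. As $2^{hp}\,2^{-l\varkappa+k(n-\varkappa)}\simeq2^{mp}\,2^{(k+l)(n-1)-ln}$, summation in $k$ and \eqref{cnt} yield
$$
\|G_i\|_{L^p(\nu)}^p\lesssim(1+i)^{s+1}2^{iq_1}\sum_l\|g_l\|_p^p .
$$
The first assertion follows on summing in $i$. Under the support assumption, \eqref{ker} gives $w_{l,m}\lesssim\rho^{n-1}2^m$ on $S_0$. Thus only $i$ with $2^{-i}\lesssim\rho^{n-1}$ occur, and we take $q_1$ close to $q$.
\end{proof}

Let $P_l=\phi(2^{-l}D)$ be Littlewood--Paley operators, with $\phi$ supported in $\{1/2\le|\xi|\le2\}$ and $\sum_lP_l^2=I$. Recall that $\sum_l\|P_lf\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$. For $s\ge1/2$,
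\begin{equation}\label{bes}
m_\beta(s)=e^{is}a_+(s)+e^{-is}a_-(s),\qquad a_\pm(s)=c_\pm s^{-\beta-\frac{n-1}2}\big(1+O(1/s)\big),\quad c_\pm\ne0,
\end{equation}
where $a_\pm$ are symbols of order $-\beta-(n-1)/2$. Expanding $a_\pm(2^lt|\xi|)\phi(\xi)$ in a Fourier series we obtain, for $2^lt\ge1$ and a fixed $c>0$,
\begin{equation}\label{exp}
|M_t^\beta P_lg(x)|\lesssim(2^lt)^{-\beta-\frac{n-1}2}\sum_\pm\sum_{\iota\in\Z^n}\frac{|U(\pm t)\varphi(2^{-l}D)g(x+c2^{-l}\iota)|}{(1+|\iota|)^{N}} .
\end{equation}
Complex conjugation reduces $U(-t)$ to $U(t)$.

\begin{proof}[Proof of Theorem \ref{A}, sufficiency part]
By the results of \cite{St,MYZ,LSSY} recalled in the introduction, it remains to treat $p>p_n$ and $\beta\ge(1-n)/p$. Write $f=\sum_lP_l^2f$. The terms with $2^lt<1$ are together dominated by the Hardy--Littlewood maximal function. For the others, linearize the supremum by a measurable function $t(x)$, and let $\nu$ be the image of Lebesgue measure under $x\mapsto(x,t(x))$. Use \eqref{exp}, and Proposition \ref{sum} with $\varkappa=n$ and with $g_l$ a translate of $P_lf$.
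\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Apply Proposition \ref{sum} with $\varkappa=n+1$, $d\nu=dx\,dt/t$ and $g_l=2^{ls}P_l^2f$, $l\ge0$. The remaining low frequency part of $U(t)$ has an integrable kernel, uniformly in $1\le t\le2$.
\end{proof}

Both proofs work for $p>q$, for either admissible $q$.

\begin{remark}
{\rm Let $m$ be supported in $[1/2,2]$ and $p_n<p<\infty$. Write $m(|D|)$ as an integral of $\widehat m(t)U(t)\varphi(D)$. H\"older's inequality and Proposition \ref{sum}, with $d\nu=dx\,dt/t$ and the single term $l=0$, give
$$
\|m(|D|)\|_{L^p\to L^p}\lesssim\Big(\int|\widehat m(t)|^{p'}(1+|t|)^{(n-1)(1-p'/2)}dt\Big)^{1/p'} .
$$
By \cite{GS}, the right-hand side is comparable to the $L^{p'}$ norm of the kernel of $m(|D|)$. This is the radial multiplier conjecture (see \cite{HNS}) for multipliers supported in an annulus.}
\end{remark}

\section{Proof of Theorem \ref{B}, sufficiency part}\label{sec:B}

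Assume \eqref{R}, \eqref{U} and $\gamma<\gamma_*$. By Theorem \ref{A} we may take $\gamma\ne0$. Put $\M f=\sup_{1\le t<2}|M_t^\beta f|$. We claim that it suffices to prove, for some $\eps>0$,
\begin{gather}
\int_{|x|\le1}(\M f)^p|x|^\gamma dx\lesssim\|f\|_p^p,\label{in}\\
\|\M f\|_p\lesssim\rho^{\gamma/p+\eps}\|f\|_p\quad\text{if }\operatorname{supp}f\subset B(0,\rho),\ \rho\le1.\label{out}
\end{gather}
Indeed, split $f=\sum f_m$ smoothly, with $f_m$ supported where $2^{m-1}\le|y|\le2^{m+1}$, and let $2^{m'}\le|x|<2^{m'+1}$. The terms with $|m-m'|\le5$ are handled by Theorem \ref{A}. The kernel of $M_t^\beta$ is supported in $|y|\le t$ and is $O(t^{-n})$ for $|y|\le t/2$. Hence the other terms, unless $t\simeq2^{m\vee m'}$, contribute at most $C\int(|x|+|y|)^{-n}|f(y)|\,dy$. This operator is bounded since $-n<\gamma<n(p-1)$. What remains is controlled by
$$
\Big(\sum_m\ind_{\{|x|\le2^m\}}\sup_{t\simeq2^m}|M_t^\beta f_m|^p\Big)^{1/p}+\sum_{m<m'}\sup_{t\simeq2^{m'}}|M_t^\beta f_m| .
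$$
After dilations, \eqref{in} and Theorem \ref{A} bound the first term, while \eqref{out} and Young's inequality in $m'-m$ bound the second. Moreover, Theorem \ref{A} implies \eqref{in} for $\gamma>0$ and \eqref{out} for $\gamma<0$.

For $\lambda=2^j\ge1$ let $\M_jf=\M(P_j^2f)$. The frequencies $j<0$ contribute at most $C|f|*(1+|\cdot|)^{-n-1}$, which satisfies both \eqref{in} and \eqref{out}. By \eqref{ker} and \eqref{exp}, the kernel of $M_t^\beta P_j^2$ is
\begin{equation}\label{kj}
O\big(\lambda^{1-\beta}(1+\lambda||x|-t|)^{-N}\big),\qquad1\le t<2 .
\end{equation}
Let $e(p)=\max\{\frac{2n-1}p-n+1,\ \frac np-\frac{n-1}2,\ 0\}$. For $1/\lambda\le\rho\le1$ and $\eps>0$,
\begin{equation}\label{loc}
\|\M_jf\|_{L^p(B(0,\rho))}\lesssim\lambda^{-\beta-(n-1)/p}(\lambda\rho)^{e(p)+\eps}\|f\|_p ,
\end{equation}
and the bound with $\rho=1$ holds on all of $\R^n$. For $p=1$ this follows from \eqref{kj}. For $p=2$ it follows from \eqref{exp}, the Sobolev inequality in $t$, and either Plancherel's theorem or the local energy estimate $\int_\R\int_{B(x_0,\rho)}|U(t)g|^2\lesssim\rho\|g\|_2^2$. For $p>p_n$ it is contained in Section \ref{sec:AC}. Interpolation gives the rest.

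\subsection{Proof of \eqref{in} for $\gamma<0$}
Let $\beta_0=\beta$ if $\beta p<1$, and let $\beta_0$ be slightly less than $1/p$ otherwise. Then $\beta_0p<1$ and $\gamma\ge1-n-\beta_0p$. Hence $\tau:=\beta_0+(n-1)/p>0$, and \eqref{U} gives $e(p)<\tau$. It suffices to show that $Tf=|x|^{-\beta_0}\sum_j\M_jf$ maps $L^p$ to $L^p(\nu)$, where $d\nu=|x|^{1-n}dx$ on the unit ball.

Let $\|f\|_p=1$ and $\Delta_\rho=\{\rho/2<|x|\le\rho\}$, with $\rho\le1$ dyadic. By \eqref{kj},
$$\|\M_jf\|_\infty\lesssim\rho^{\beta_0-1/p}(\lambda\rho)^{1/p-\beta_0}.$$
For $\lambda\rho\ge1$, \eqref{loc} bounds the $L^p$ average of $\M_jf$ over $\Delta_\rho$ by $C\rho^{\beta_0-1/p}(\lambda\rho)^{e(p)+\eps-\tau}$. So, for $s$ slightly larger than $p$, the $L^s$ averages are summable in $j$, and the $L^s$ average of $Tf$ over $\Delta_\rho$ is $O(\rho^{-1/p})$. Since $\nu(\Delta_\rho)\simeq\rho$,
$$
\nu\{Tf>\alpha\}\lesssim\sum_\rho\rho\min\big(1,(\alpha\rho^{1/p})^{-s}\big)\lesssim\alpha^{-p}.
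$$
For fixed $\beta_0$ the conditions used are open in $p$. The Marcinkiewicz theorem gives the strong type.

\subsection{Proof of \eqref{out} for $\gamma>0$}
Put $b_1=n-1+\beta-n/p$ and $b_2=n-1+2\beta-2/p$. The hypotheses say that $\gamma/p<\min(b_1,b_2,n/p')$. Let $\|f\|_p=1$ and let $\eps>0$ be arbitrary.

By \eqref{kj}, $\|\M_jf\|_p\lesssim\lambda^{1-\beta}\rho^{n/p'}$, so the range $\lambda\le1/\rho$ contributes $O(\rho^{\min(b_1,n/p')-\eps})$. If $p\le2$, the global form of \eqref{loc} gives $\|\M_jf\|_p\lesssim\lambda^{-b_1+\eps}$, which handles $\lambda>1/\rho$.

Let $p>2$. On functions supported in $B(0,\rho)$, $\M_j$ has $L^\infty$ norm $O(\lambda^{-\beta}\rho^{n-1})$, by \eqref{kj}. Interpolation with $L^2$ gives $\|\M_jf\|_p\lesssim\lambda^{-\beta-(n-2)/p+\eps}\rho^{(n-1)(1-2/p)}$. Hence the range $\rho^{-1}\le\lambda\le\rho^{-2}$ contributes $O(\rho^{\min(b_1,b_2)-3\eps})$.

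Finally, let $\lambda>\rho^{-2}$. If $p\le p_n$, then $\|\M_jf\|_p\lesssim\lambda^{-b_2/2+\eps}$, which suffices. If $p>p_n$, note that $P_jf$ differs from $g_j=\ind_{B(0,2\rho)}P_jf$ by $O(\lambda^{-N})$ in $L^p$. By \eqref{exp} and the last part of Proposition \ref{sum}, this range contributes at most
$$C\rho^{2(\beta+(n-1)/p)}\rho^{n-1-2n/p-\eps}=C\rho^{b_2-\eps}.$$
This completes the proof. \qed

\section{Proof of Theorems \ref{A} and \ref{B}, necessity parts}\label{sec:nec}

Restriction to radial functions and \cite[Theorem A]{NRS} give the necessity in Theorem \ref{A}, and also \eqref{R} in Theorem \ref{B}. Testing the weighted inequality on $f(\cdot-x_0)$, with $f\in C_c^\infty$ and $|x_0|\to\infty$, gives the unweighted inequality. Hence \eqref{U} is necessary in Theorem \ref{B}. In particular $\gamma_*>0$.

It remains to show that $\gamma\le\gamma_*$ when $\gamma>0$. We use a Knapp example, cf.\ \cite[Section 3]{LSSY}. Write $x=(x_1,\tilde x)$. Let $\widehat f\ge0$ be a bump of integral $1$ adapted to $\{|\xi_1-\lambda|\le c\lambda,\ |\tilde\xi|\le c\lambda^{1/2}\}$, with $c$ small and $\lambda$ large. Then $\int|f|^p|x|^\gamma dx\lesssim\lambda^{-(\gamma+n+1)/2}$. Take $1\le x_1\le2$, $|\tilde x|\le\lambda^{-1/2}$ and $t=x_1$. In \eqref{bes}, the term with $a_-$ has phase $x\cdot\xi-t|\xi|=O(c)$, while the term with $a_+$ contributes $O(\lambda^{-N})$. So $|M_t^\beta f(x)|\gtrsim\lambda^{-\beta-(n-1)/2}$, and boundedness forces
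$$
\lambda^{-(\beta+(n-1)/2)p-(n-1)/2}\lesssim\lambda^{-(\gamma+n+1)/2}.
$$
This means that $\gamma\le\gamma_*$. \qed

\section{Proof of Proposition \ref{level}}\label{sec:level}

Fix a small $\eta>0$. Implicit constants may depend on $\eta$, but constants $C$ in exponents do not.

\subsection{Wave packets}
For $\theta\in\Theta_d$ choose real multipliers $\chi_\theta$, smoothly adapted to the sectors $\{|\xi|\simeq1,\ |\xi/|\xi|-\theta|\le2d^{-1/2}\}$, with $\sum\chi_\theta^2\le1$ and equality on $\operatorname{supp}\varphi$. The corresponding operators are denoted by the same letters. Then
\begin{equation}\label{pl}
\sum\|\chi_\theta g\|_2^2\le\|g\|_2^2,\qquad\Big\|\sum\chi_\theta g_\theta\Big\|_2^2\le\sum\|g_\theta\|_2^2 .
\end{equation}
For $z=(x,t)$ put
$$
\|z\|_{d,\theta}=|x\cdot\theta+t|+d^{-1/2}|x+t\theta|+d^{-1}|t| .
$$
This norm decreases with $d$. It changes by a bounded factor when $\theta$ moves by $O(d^{-1/2})$. The kernel $K_\theta$ of $U(t)\chi_\theta$ satisfies
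\begin{align}
|K_\theta(z)|&\lesssim d^{-\frac{n-1}2}(1+\|z\|_{d,\theta})^{-N},&&|t|\lesssim d,\label{k1}\\
|K_\theta(z)|&\lesssim|t|^{-\frac{n-1}2}\big(1+||x|-|t||+d^{1/2}|x/t+\theta|\big)^{-N},&&|t|\ge d.\label{k2}
\end{align}
The first bound comes from integration by parts. For the second, split the sector into subsectors of aperture $|t|^{-1/2}$ as in \cite{SSS}, apply \eqref{k1} to each, and sum. Both bounds persist if $\chi_\theta$ is multiplied by $\varphi$, or by $\chi_{\theta'}$ with $\theta'\in\Theta_{d'}$, $d'\le d$. In particular $\|K_\theta(\cdot,t)\|_1\lesssim(1+|t|/d)^{(n-1)/2}$.

For $t\ge d$, say that $(y,\theta)$ is \emph{$L$-tangent to $z$ at scale $d$} if
$$
\big||y-x|-t\big|\le L^2,\qquad\Big|\theta-\frac{y-x}{|y-x|}\Big|\le Ld^{-1/2}.
$$
If $d\le t\le2d$, $1\le L\le d^{1/2}/2$ and $\|z-(y,0)\|_{d,\theta}\le L$, then $(y,\theta)$ is $CL$-tangent to $z$.

We shall use Lemma \ref{tan} in a rescaled form. Put $c_1=c_0/8$ and let $d$ be large. Let $J\subset\R^n$ have diameter $O(d)$, and let $A,B\subset\{t\ge d\}$ with $\#A\le d^{1+c_1}$. Let $O_\theta$ be the set of $y\in J$ such that $(y,\theta)$ is $Cd^\eta$-tangent at scale $d$ to some $z\in A$ and $z'\in B$ with $|d/t-d/t'|\gtrsim d^{-\eta}$. Then
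\begin{equation}\label{ov}
\sum_{\theta\in\Theta_d}|O_\theta|\lesssim d^{n-1-c_1}(\#A+\#B).
\end{equation}
Indeed, dilate by $1/d$, replace each $\theta$ by the cap of radius $d^{-1/2}$ around it, and take $r\simeq d^{\eta-1/2}$. Lemma \ref{tan} bounds the sum by $Cd^{(n-1)/2}d^nr^{n+1+c_0}(\#A+\#B)$.

Call $u=U(t)g$ an \emph{$R$-wave} if $g\in L^2$ has spectrum in $\operatorname{supp}\varphi$ and
\begin{equation}\label{wave}
|\chi_\theta u|\lesssim d^{-(n-1)/2}\qquad\text{for }|t|\le4R,\ 1\le d\le R,\ \theta\in\Theta_d .
\end{equation}
With $f$ as in Proposition \ref{level}, $u_R=R^{-(n-1)/2}U(t)\varphi(D)f$ is an $R$-wave.

Let $Q$ be a cube of side $d\le R/8$ meeting $\{R\le t\le2R\}$, and let its time interval be $[t_Q+d,t_Q+2d]$. For $A\subset Q$ and $\theta\in\Theta_d$ put
\begin{gather*}
W_\theta(A)=\{y:\|z-(y,t_Q)\|_{d,\theta}\le d^\eta\text{ for some }z\in A\},\\
g_\theta=\ind_{W_\theta(A)}\,\chi_\theta u(\cdot,t_Q),\qquad\E_Q(A;u)=\sum_\theta\|g_\theta\|_2^2,\qquad u_{Q,A}=\sum_\theta U(t-t_Q)\chi_\theta g_\theta .
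\end{gather*}
The sets $W_\theta(A)$ lie within distance $O(d)$ of the spatial centre $x_Q$ of $Q$. By \eqref{pl}, $\|u_{Q,A}(\cdot,t)\|_2^2\le\E_Q(A;u)$.

\subsection{The estimate in one cube}
If $F$ has bounded spectrum in $\R^{n+1}$ and $A$ is separated, then $\sum_A|F|^q\lesssim\|F\|_q^q$. Fix a Schwartz function $\psi$ with $\psi\ge1$ on $[-4,4]$ and $\widehat\psi$ compactly supported. Inserting the factor $\psi(t/R)$ and using \eqref{LS}, we get for separated $A\subset\{|t|\le4R\}$
\begin{equation}\label{samp}
\sum_{(x,t)\in A}|U(t)\varphi(D)g(x)|^q\lesssim_\eps R^{(n-1)(q/2-1)+\eps}\|g\|_q^q .
\end{equation}

\begin{lem}\label{one}
Let $Q$ be as above and let $A\subset Q$ be separated. Then $\sum_A|u_R|^q\lesssim d^{1+C\eta}$. If $d^2\le R$, then moreover
\begin{equation}\label{onee}
\sum_A|u_R|^q\lesssim d^{C\eta}\E_Q(A;u_R)+d^{-N}.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $d^2>R$. By \eqref{ker}, the part of $f$ outside $\{||y-x_Q|-t_Q|\le Cd\}$ contributes $O(d^{-N})$ to $u_R$ on $Q$. This shell has measure $O(R^{n-1}d)$, so \eqref{samp} gives the first claim.

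Now let $d^2\le R$, $L=d^\eta$ and $\E=\E_Q(A;u_R)+d^{-N}$. We begin with a non-concentration bound, akin to the wave packet density of \cite{GHLW}. For $x_0\in W_\theta(A)$ and $k\ge1$,
\begin{equation}\label{car}
\int_{\|(x-x_0,0)\|_{d,\theta}\le k}|g_\theta(x)|^2dx\lesssim L^nk\,d^{-(n-1)/2}.
\end{equation}
Indeed, by \eqref{k2}, up to an error $O(d^{-N})$ the value $g_\theta(x)$ depends only on $f(y)$ with $||y-x|-t_Q|\le L$ and $|(y-x)/t_Q-\theta|\le Ld^{-1/2}$. Here $|x-x_0|\lesssim d$ and $t_Q\gtrsim d^2$. So all these $y$ satisfy $||y-x_0|-t_Q|\lesssim Lk$ and $|(y-x_0)/t_Q-\theta|\lesssim Ld^{-1/2}$. They fill a set of measure $O(L^nkR^{n-1}d^{-(n-1)/2})$, and \eqref{car} follows from Plancherel's theorem and $|f|\le1$. Taking $k\simeq d$ gives $\E\lesssim L^nd$, so it remains to prove \eqref{onee}.

Translate time so that $t_Q=0$, and put $F_\theta=\psi(t/d)U(t)\chi_\theta g_\theta$ and $F=\sum F_\theta$. By \eqref{k1} and \eqref{wave}, $u_R-(u_R)_{Q,A}=O(d^{-N})$ on $A$. Thus it suffices to show that $\|F\|_q^q\lesssim L^C\E$.

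If $q=2(n+1)/(n-1)$, then \eqref{D}, H\"older's inequality and $|g_\theta|\lesssim d^{-(n-1)/2}$ give
$$
\|F\|_q^q\lesssim L\,d^{\frac{n-1}4(q-2)}\,d\sum\|g_\theta\|_q^q\lesssim L\,d^{1-\frac{n-1}4(q-2)}\E=L\E .
$$

Let $q=p_n$, so that $2<q\le4$. Define
$$
V(x,t)^2=d^{(n-1)/2}\sum_\theta\int|K_\theta(x-y,t)|^2|g_\theta(y)|^2dy .
$$
For $|t|\le Ld$, the kernel $K_\theta(\cdot,t)$ has $L^1$ norm $O(d^{-N})$ outside a set of measure $O(L^Cd^{(n-1)/2})$. For $|t|>Ld$ the factor $\psi(t/d)$ is negligible. Hence \eqref{SF} and the Cauchy--Schwarz inequality give
$$
\|F\|_q\lesssim L^C\|V\|_{L^q(|t|\le Ld)}+d^{-N}.
$$
Now $V$ is the norm of a Hilbert space valued wave, and \eqref{LS} extends to such waves. Starting from time $-T$, where $T=d^2$, we get
$$
\|V\|_{L^q(|t|\le Ld)}^q\lesssim L\,T^{(n-1)(q/2-1)}\|V(\cdot,-T)\|_q^q .
$$
By Plancherel's theorem, $\|V(\cdot,-T)\|_2^2\lesssim\E$. By H\"older's inequality it remains to prove
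\begin{equation}\label{L4}
\|V(\cdot,-T)\|_4^4\lesssim L^CT^{1-n}\E .
\end{equation}

We use C\'ordoba's argument \cite{Co}. By \eqref{k2}, up to a negligible error $|K_\theta(\cdot,-T)|^2\lesssim T^{1-n}\ind_{\Sigma_\theta}$, where
$$\Sigma_\theta=\{x:||x|-T|\le L,\ |x/T-\theta|\le Ld^{-1/2}\}.$$
The sets $\Sigma_\theta+W_\theta(A)$ overlap $O(L^{n-1})$ times. Let $|y|\lesssim d$. If $x\in\Sigma_\theta\cap(\Sigma_\theta+y)$ and $\omega=x/|x|$, then $|y\cdot\omega|\lesssim L$. This forces $\|(y,0)\|_{d,\theta}\lesssim L(1+d^{-1/2}|y|)$, and confines $\omega$ to a band of width $O(L/|y|)$. Therefore
$$
|\Sigma_\theta\cap(\Sigma_\theta+y)|\lesssim L^CT^{n-1}d^{-(n-1)/2}\big(1+\|(y,0)\|_{d,\theta}\big)^{-1}.
$$
Consequently, up to a negligible error,
$$
\|V(\cdot,-T)\|_4^4\lesssim L^CT^{1-n}d^{(n-1)/2}\sum_\theta\iint\frac{|g_\theta(y)|^2|g_\theta(y')|^2}{1+\|(y-y',0)\|_{d,\theta}}\,dy\,dy' .
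$$
Summing \eqref{car} over dyadic $k\lesssim d$ gives \eqref{L4}.
\end{proof}

The first bound of Lemma \ref{one} proves part (a) of Proposition \ref{level}. More precisely, for cubes of side $1\le d\le R$,
\begin{equation}\label{KT}
\#(E_R\cap Q)\lesssim\alpha^{-q}d^{1+C\eta},\qquad E_R:=E\cap\{R\le t<2R\}.
\end{equation}

\subsection{Summation over cubes}
Let $b$ be a large integer depending on $\eta$, and let $\rho\le R/8$ be large. Consider nested grids $\mathcal Q_d$ of cubes of sides $d=\rho b^j\le R/8$, $j\ge0$.

\begin{lem}\label{bessel}
Let $u$ be an $R$-wave and let $A\subset\{R\le t<2R\}$ be finite. Suppose that $\#(A\cap Q)\le d^{1+c_1}$ and $\operatorname{dist}(A,\partial Q)\ge d^{1-\eta}$ for all these $d$ and all $Q\in\mathcal Q_d$. Then
$$
\sum_{Q\in\mathcal Q_\rho}\E_Q(A\cap Q;u)\lesssim\|u(\cdot,0)\|_2^2+\rho^{-c_1}\#A .
$$
\end{lem}

\begin{proof}
Let $Q'$ be a child of $Q\in\mathcal Q_d$, of side $d'=d/b$, with $A'=A\cap Q'\neq\emptyset$. We claim that
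\begin{equation}\label{mono}
\E_{Q'}(A';u)\le\E_Q(A';u)+O(d^{-N}).
\end{equation}
Let $\theta'\in\Theta_{d'}$ and $z'=(y',t_{Q'})$, where $\|z-z'\|_{d',\theta'}\le d'^\eta$ for some $z\in A'$. If $\theta\in\Theta_d$ and $\chi_\theta\chi_{\theta'}\ne0$, then
$$
\|z-z'\|_{d,\theta}\le\|z-z'\|_{d',\theta}\le Cd'^\eta\le d^\eta/2,
$$
provided that $b^\eta\ge2C$. So $\|z'-(y,t_Q)\|_{d,\theta}\ge d^\eta/2$ for all $y$ outside the set $W_\theta(A')$ associated with $Q$. By \eqref{k1} and \eqref{wave}, $\chi_{\theta'}(u-u_{Q,A'})(z')=O(d^{-N})$. Using \eqref{pl} we obtain
$$
\E_{Q'}(A';u)^{1/2}\le\|u_{Q,A'}(\cdot,t_{Q'})\|_2+O(d^{-N})\le\E_Q(A';u)^{1/2}+O(d^{-N}).
$$
Since $\E_Q(A';u)\lesssim d^n$, this proves \eqref{mono}.

Let $O_\theta$ be the set of points lying in $W_\theta(A\cap Q')$ for at least two children $Q'$, these sets being associated with $Q$. By \eqref{wave},
$$
\sum_{Q'}\E_Q(A\cap Q';u)\le\E_Q(A\cap Q;u)+Cd^{1-n}\sum_\theta|O_\theta| .
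$$
A point of $O_\theta$ comes from $z,z'\in A\cap Q$ with $|z-z'|\gtrsim d^{1-\eta}$ and $\|z-z'\|_{d,\theta}\le2d^\eta$. These conditions imply $|t-t'|\gtrsim d^{1-\eta}$. Measuring time from $t_Q$ and applying \eqref{ov}, we bound the last term by $Cd^{-c_1}\#(A\cap Q)$. Together with \eqref{mono}, this gives
$$
\sum_{Q'\in\mathcal Q_{d/b}}\E_{Q'}(A\cap Q';u)\le\sum_{Q\in\mathcal Q_d}\E_Q(A\cap Q;u)+Cd^{-c_1}\#A .
$$
The coefficient of the first sum on the right is exactly $1$, so we may iterate. At the top scale $d\simeq R$ there are $O(1)$ relevant times $t_Q$, and the balls $B(x_Q,Cd)$ have bounded overlap. By \eqref{pl}, the sum at that scale is $O(\|u(\cdot,0)\|_2^2)$.
\end{proof}

\subsection{Summation over dyadic times}
Let $R_0$ be large and $K=R_0^{\eta/2}$. Suppose that $E$ is finite, and that for dyadic $R>R_0$ every cube of side $R$ contains at most $R^{1+c_1/2}$ points of $E_R$. For such $R$ and $\theta\in\Theta_R$ put
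$$
V_\theta^R=\{y:\|z-(y,0)\|_{R,\theta}\le K\text{ for some }z\in E_R\},\qquad\mathcal F_R=\sum_\theta\int_{V_\theta^R}|\chi_\theta f|^2 ,
$$
and let $\mathcal N=\sum_{R>R_0}R^{n-1}\#E_R$. Note that $|\chi_\theta f|\lesssim1$ and $\sum_\theta|V_\theta^R|\lesssim K^nR^{n-1}\#E_R$.

\begin{lem}\label{times}
We have $\sum_{R>R_0}\mathcal F_R\lesssim\|f\|_2^2+K^nR_0^{-c_1}\mathcal N$.
\end{lem}

\begin{proof}
Splitting the sum in two, we may assume that distinct values of $R$ differ by a factor of at least $4$. Let $Z_\theta^R$ be the set of $y\in V_\theta^R$ such that $(y,\theta)$ is $CR^\eta$-tangent at scale $R$ to a point of some $E_{R'}$, $R'>R$. Partition $\R^n$ into cubes $J$ of side $R$. Let $A_J$ and $B_J$ consist of those points of $E_R$ and of $\bigcup_{R'>R}E_{R'}$, respectively, whose spheres $\{|y-x|=t\}$ pass within distance $R$ of $J$. Then $\#A_J\le R^{1+c_1}$ and $\sum_J(\#A_J+\#B_J)\lesssim R^{1-n}\mathcal N$. By \eqref{ov}, $\sum_\theta|Z_\theta^R|\lesssim R^{-c_1}\mathcal N$.

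It therefore suffices to estimate $S=\sum_R\langle w_R,f\rangle$, where
$$
w_R=\sum_\theta\chi_\theta\big(\ind_{V_\theta^R\setminus Z_\theta^R}\chi_\theta f\big).
$$
By \eqref{pl}, $\|w_R\|_2^2\le\langle w_R,f\rangle$. Let $R'>R$, $\theta'\in\Theta_{R'}$ and $L=R^\eta$. Only $O(1)$ directions $\theta\in\Theta_R$ have $\chi_\theta\chi_{\theta'}\ne0$. Up to an $L^1$ error $O(1/R)$, the kernel of $\chi_{\theta'}\chi_\theta$ is supported on sums $y_1+y_2$ with $\|(y_1,0)\|_{R',\theta'}\le L$ and $\|(y_2,0)\|_{R,\theta}\le L$.

If $y'\in V_{\theta'}^{R'}$, then $(y'-y_1,\theta')$ is $CL$-tangent at scale $R'$ to some $z'\in E_{R'}$. Subtracting $y_2$ changes the distance to $x'$ by $O(L^2)$, and the direction by $O(LR^{-1/2})$. So $(y'-y_1-y_2,\theta)$ is $CL$-tangent to $z'$ at scale $R$, and hence $y'-y_1-y_2\notin V_\theta^R\setminus Z_\theta^R$. It follows that
$$
|\langle w_R,w_{R'}\rangle|\lesssim R^{-1}\sum_{\theta'}|V_{\theta'}^{R'}| .
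$$
Thus $S\le\|f\|_2\|\sum w_R\|_2\le\|f\|_2(S+CK^nR_0^{-1}\mathcal N)^{1/2}$, which gives the lemma.
\end{proof}

\subsection{Proof of part (b)}
We may assume that $E$ is finite and that $\alpha$ is small in terms of $\eta$. Set
$$
\rho=\alpha^{-4q/c_1},\qquad R_0=\rho^{4/\eta},\qquad K=R_0^{\eta/2}=\rho^2 .
$$
By \eqref{samp} with $\eps=\eta^2$,
$$
\sum_{R\le R_0}R^{n-1}\#E_R\lesssim\rho^{4\eta}\alpha^{-q}\|f\|_2^2 .
$$

Let $R>R_0$. By \eqref{KT}, $\#(E_R\cap Q)\le d^{1+c_1/2}$ for cubes of side $d\in[\rho,R]$. Translate the nested grids by a random vector. A given point violates the distance condition in Lemma \ref{bessel} with probability $O(\rho^{-\eta})$. So, for some translation, that condition holds for a set $A\subset E_R$ with $\#A\ge\#E_R/2$. Put
$$
v_R=R^{-(n-1)/2}U(t)\varphi(D)\sum_{\theta\in\Theta_R}\chi_\theta\big(\ind_{V_\theta^R}\chi_\theta f\big).
$$
By \eqref{k1}, this is an $R$-wave, since a sector at scale $d$ meets $O((R/d)^{(n-1)/2})$ sectors at scale $R$. Also $\|v_R(\cdot,0)\|_2^2\lesssim R^{1-n}\mathcal F_R$. As $K=\rho^2$, \eqref{k1} shows that $\chi_\theta(u_R-v_R)=O(\rho^{-N})$ within distance $O(\rho)$ of $E_R$, for all $\theta\in\Theta_\rho$. Hence
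$$\E_Q(A\cap Q;u_R)\le2\E_Q(A\cap Q;v_R)+O(\rho^{-N}),\qquad Q\in\mathcal Q_\rho .$$

Apply \eqref{onee} in each cube of $\mathcal Q_\rho$ that meets $A$, and then apply Lemma \ref{bessel} to $v_R$. This gives
$$
\alpha^q\#E_R\lesssim\rho^{C\eta}\big(R^{1-n}\mathcal F_R+\rho^{-c_1}\#E_R\big).
$$
Multiply by $R^{n-1}$, sum, and use Lemma \ref{times}. Since $K^nR_0^{-c_1}\le\rho^{-c_1}$ for small $\eta$,
$$
\alpha^q\mathcal N\lesssim\rho^{C\eta}\big(\|f\|_2^2+\rho^{-c_1}\mathcal N\big).
$$
As $\alpha^q=\rho^{-c_1/4}$, the last term can be absorbed. Thus $\mathcal N\lesssim\alpha^{-q-C\eta}\|f\|_2^2$, and $\eta$ is arbitrarily small. \qed

\section{Proof of Lemma \ref{tan}}\label{sec:tan}

\subsection{Tangencies of parabolas}
Let $0<r,\kappa<1$. Take finite indexed families $A,B$ of real polynomials of degree at most $2$ in one variable, with coefficients bounded by $1/\kappa$. In this section $N=\#A+\#B$. An \emph{$(r,\kappa)$-system of size $N$} is a random triple $(a,b,\theta)\in A\times B\times[0,1)$ such that
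\begin{itemize}
\item[(S1)] $|a_0''-b_0''|\ge\kappa$ for all $a_0\in A$, $b_0\in B$;
\item[(S2)] $|(a-b)(\theta)|\le r^2/\kappa$ and $|(a-b)'(\theta)|\le r/\kappa$ almost surely;
\item[(S3)] $\Pr(a=a_0,\theta\in I)$ and $\Pr(b=b_0,\theta\in I)$ are at most $|I|/(\kappa N)$, for all indices $a_0,b_0$ and all intervals $I$.
\end{itemize}

\begin{lem}\label{par}
There is $c>0$ such that, for $r<c$, every $(r,r^c)$-system has size greater than $r^{-2-c}$.
\end{lem}

\begin{proof}
Let $\sigma$ be the infimum of those $s$ for which there is a sequence of systems with $r\to0$, $\kappa=r^{o(1)}$ and $N=r^{-s+o(1)}$. If the lemma fails, then $0\le\sigma\le2$. By a diagonal argument the infimum is attained, and we fix a sequence attaining it.

All limits are taken along a fixed free ultrafilter. We write $H$ for the limit of Shannon entropy divided by $\log(1/r)$. We say that one variable \emph{determines} another if it leaves $r^{-o(1)}$ possible values for it; the conditional entropy is then $0$. For $0\le x\le1$, $[\,\cdot\,]_x$ denotes rounding down to the grid of mesh $r^x$. Polynomials are identified with points of $\R^3$.

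\medskip\noindent\textbf{Step 0: regularization.}
Let $\mu$ be the law of $a$. Discard the indices with $\mu(a)<1/(2N)$. Let $m\to\infty$ slowly. Sort the remaining indices according to the masses of the cubes of side $r^{j/m}$ containing them, $0\le j\le m$, up to factors $r^{1/m}$. Some class has probability $r^{o(1)}$. Conditioning on it, we again get a system with $\kappa=r^{o(1)}$, and we keep the same notation.

The function $h(x)=H([a]_x)$ is nondecreasing and $3$-Lipschitz, and $h(0)=0$. By construction,
\begin{equation}\label{fro}
\text{every ball of radius $r^x$ has $\mu$-mass at most $r^{h(x)-o(1)}$,}
\end{equation}
uniformly in $x\in[0,1]$. Put $\tau=[\theta]_1$. By (S3), and since $\mu(a)\ge1/(2N)$,
\begin{equation}\label{ind}
\Pr(\tau=\tau_0\mid a)\le r^{1-o(1)},\qquad H(a,\tau)\ge\sigma+1,\qquad H(b,\tau)\ge\sigma+1 .
\end{equation}
Also $H(a),H(b)\le\sigma$ and $H([\theta]_x)=x$.

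For $0<x\le1$ let $\delta=r^{x/2}$ and $\theta_0=[\theta]_{x/2}$, and define
\begin{gather*}
P_x=\big(\theta_0,[a(\theta_0)]_x,[a'(\theta_0)]_{x/2}\big),\qquad\Pi(x)=H(P_x),\\
T(x)=H\big([a(\tau)]_x,[a'(\tau)]_x\,\big|\,\tau\big),\qquad L(x)=H\big([a(\tau)]_x\,\big|\,[a]_{x/2},\tau\big).
\end{gather*}
By (S2) and Taylor's formula, each of $(a,\theta_0)$ and $(b,\theta_0)$ determines $P_x$.

\medskip\noindent\textbf{Step 1: $\Pi(x)\le3x/2$.}
For a value $P$ of $P_x$, let $N_P$ be the number of indices in $A\cup B$ that occur together with $P$ with positive probability. Then $\sum_PN_P\le r^{-o(1)}N/\delta$. For a suitable $\kappa_1=r^{o(1)}$, the values $P$ with $\Pr(P)<\kappa_1\delta N_P/N$ therefore have total probability $o(1)$.

Condition on any other value $P$. Let $\ell$ be the affine function whose value and slope at $\theta_0$ are recorded in $P$. Replace $\theta$ by $(\theta-\theta_0)/\delta$, and each occurring polynomial $g$ by $s\mapsto\delta^{-2}(g-\ell)(\theta_0+\delta s)$. Second derivatives are unchanged, and the probabilities in (S3) are at most $|I|/(\kappa\kappa_1N_P)$. We obtain an $(r/\delta,r^{o(1)})$-system of size $N_P$.

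Since $r/\delta\le r^{1/2}$, the definition of $\sigma$ gives $N_P\ge(r/\delta)^{-\sigma+o(1)}$, uniformly in these $P$. So there are at most $\delta^{-1-\sigma}r^{-o(1)}$ of them, and $\Pi(x)\le(1+\sigma)x/2\le3x/2$.

\medskip\noindent\textbf{Step 2: $h(x)\ge T(x)\ge\Pi(x)$.}
The first inequality is clear. Let $Y=(\tau,[a(\tau)]_x,[a'(\tau)]_x,P_x)$. Its first three entries determine the last, so $H(Y)=1+T(x)$. Choose $b^*$ conditionally independent of $a$ given $Y$, with $(b^*,Y)$ distributed as $(b,Y)$. By \eqref{ind},
$$
H(a,b^*,Y)=H(a,Y)+H(b,Y)-H(Y)\ge2\sigma+1-T(x).
$$
On the other hand, $|(a-b^*)'(\tau)|\le r^{x-o(1)}$. By (S1), the pair $(a,b^*)$ leaves at most $r^{x-1-o(1)}$ values for $\tau$. Since $(a,\tau)$ determines $Y$, we get $H(a,b^*,Y)\le H(a,b^*)+1-x$. Finally,
$$
H(a,b^*)\le H(a,P_x)+H(b,P_x)-H(P_x)\le2(\sigma+x/2)-\Pi(x).
$$
These three bounds give $T(x)\ge\Pi(x)$.

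\medskip\noindent\textbf{Step 3: $\Pi(x)\ge x/2+T(x/2)+L(x)$.}
Each of $P_x$ and $\tau$ determines $\theta_0$, so $\Pi(x)\ge x/2+H(P_x\mid\tau)$. The pair $(P_x,\tau)$ determines $[a(\tau)]_x$ and $[a'(\tau)]_{x/2}$. Apply the chain rule, first revealing $[a(\tau)]_{x/2}$ and $[a'(\tau)]_{x/2}$. These are determined by $([a]_{x/2},\tau)$, and the claim follows.

\medskip\noindent\textbf{Step 4: a projection estimate.}
We show that
\begin{equation}\label{proj}
h(x/2)+2L(x)\ge M(x):=\min_{x/2\le y\le x}\big(h(y)+2(x-y)\big).
\end{equation}
Let $\tau_1,\tau_2$ be conditionally independent copies of $\tau$ given $a$, and put
$$Z=\big([a]_{x/2},[a(\tau_1)]_x,[a(\tau_2)]_x\big).$$
Then $H(Z\mid\tau_1,\tau_2)\le h(x/2)+2L(x)$. Let $\mathcal C$ be the random set of those $\tilde a\in A$ that give the same $Z$ as $a$, for the given $\tau_1,\tau_2$. Fix a small $\eps>0$. By \eqref{ind}, the event $\mathcal G=\{|\tau_1-\tau_2|\ge r^\eps\}$ has probability $1-o(1)$.

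Fix $a$ and $\tilde a$ such that $g=\tilde a-a$ has norm $\simeq r^y$, where $x/2\le y\le x-3\eps$. Suppose that $|g|\le r^x$ at two points $s_1,s_2\in[0,1]$ at least $r^\eps$ apart. Then $g(s)=k(s-s_1)(s-s_2)+O(r^{x-\eps})$ on $[0,1]$, with $|k|\simeq r^y$. So $\{|g|\le r^x\}\cap[0,1]$ lies in two intervals of length $O(r^{x-y-2\eps})$. By \eqref{ind},
$$\Pr(\mathcal G,\ \tilde a\in\mathcal C\mid a)\le r^{2(x-y)-5\eps}.$$
Sum over $\tilde a$ using \eqref{fro}, estimating this probability by $1$ when $|g|\lesssim r^{x-3\eps}$. We get $\mathbb E[\ind_{\mathcal G}\mu(\mathcal C)]\le r^{M(x)-C\eps}$. By Markov's inequality, $\mu(\mathcal C)\le r^{M(x)-2C\eps}$ with probability $1-o(1)$.

Compare the conditional law of $a$ given $(Z,\tau_1,\tau_2)$ with $\mu$ normalized on $\mathcal C$. Gibbs' inequality gives
$$H(a\mid Z,\tau_1,\tau_2)\le H(a)-M(x)+2C\eps.$$
Also $H(a\mid\tau_1,\tau_2)=H(a)$, by \eqref{ind}. Thus $H(Z\mid\tau_1,\tau_2)\ge M(x)-2C\eps$, and \eqref{proj} follows.

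\medskip\noindent\textbf{Step 5: conclusion.}
Since $h$ is nondecreasing and $3$-Lipschitz, \eqref{proj} implies $L(x)\ge\frac13(h(x)-h(x/2))$. By Steps 2 and 3,
$$
\Pi(x)\ge\frac x2+\Pi(x/2)+\frac13\big(h(x)-h(x/2)\big).
$$
Iteration gives $\Pi(x)\ge x+h(x)/3$. Combined with $\Pi(x)\le h(x)$ and $\Pi(x)\le3x/2$, this forces $\Pi(x)=h(x)=3x/2$ on $(0,1]$. But then $M(1)=3/2$, so $L(1)\ge3/8$ by \eqref{proj}. Steps 2 and 3 now give
$$\Pi(1)\ge\tfrac12+\tfrac34+\tfrac38>\tfrac32,$$
a contradiction.
\end{proof}

\subsection{Reduction of spheres to parabolas}
Let $c_0=c/10$, with $c<1$ as in Lemma \ref{par}. We may assume that $r$ is small. Since $|\Lambda_z|\lesssim r^{n+1}$, Lemma \ref{tan} is trivial if $\#B\ge r^{-2-2c_0}$. So let $N=\#A+\#B\le2r^{-2-2c_0}$. By a finite decomposition and rotations, we may restrict $X$ to $\omega_n\ge1/2$.

Write $y=(\bar y,y_n)$ and $C_1=C_0+2$. Introduce the coordinates
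$$
\zeta=\frac{\bar\omega}{1+\omega_n},\qquad\xi=\bar y+(C_1-y_n)\zeta,\qquad v=y_n-(C_1-y_n)|\zeta|^2,\qquad w=-2\zeta .
$$
The map $(y,\omega)\mapsto(\xi,v,w)$ is injective, with bounded image and Jacobian $\simeq1$. For $z=(x,t)$ with $\Lambda_z\cap X\neq\emptyset$, let
$$
a_z(\xi)=t+x_n-\frac{|\xi-\bar x|^2}{t-x_n+C_1}.
$$
If $y=x+t\omega$, a direct computation gives $\xi-\bar x=(t-x_n+C_1)\zeta$. Hence $v=a_z(\xi)$ and $w=\nabla a_z(\xi)$. Moreover, $t-x_n+C_1=t(1+\omega_n)+C_1-y_n\ge1$.

Every point of $\Lambda_z$ arises from such a pair $(y,\omega)$ by moving $y$ by $O(r^2)$ and $\omega$ by $O(r)$. Under this move, $\xi$ and $w$ change by $O(r)$, and $v$ changes by $w\cdot\Delta\xi+O(r^2)$, where $\Delta\xi$ is the change in $\xi$. Therefore $a_z$ has bounded coefficients, and on $\Lambda_z\cap X$
$$
|v-a_z(\xi)|\lesssim r^2,\qquad|w-\nabla a_z(\xi)|\lesssim r,\qquad\partial_1^2a_z=\frac{-2}{t(1+\omega_n)+C_1-y_n}+O(r).
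$$
In particular, $|\partial_1^2a_z-\partial_1^2a_{z'}|\gtrsim r^{c_0}$ for the pairs that contribute to $X$.

Suppose that $|X|\ge r^{n+1+c_0}N$. Choose a uniformly random point of $X$, together with a pair $(z,z')$ that produces it. For each $z_0$, the density of $\xi$ on the event $\{z=z_0\}$ is $O(r^{n+1}/|X|)=O(r^{-c_0}/N)$. The same holds for $z'$.

Condition on an event of probability $\gtrsim r^{4c_0}$ on which $\xi_1$ lies in a fixed unit interval, and $\partial_1^2a_z$ and $\partial_1^2a_{z'}$ lie in two fixed intervals of length $r^{2c_0}$. If $n\ge3$, condition further on a value of $(\xi_2,\dots,\xi_{n-1})$ at which this vector has density $\gtrsim1$. Regard the occurring $a_z$ and $a_{z'}$ as polynomials in $\xi_1$. After a translation they form an $(r,r^{6c_0})$-system of size at most $2r^{-2-2c_0}$. This contradicts Lemma \ref{par}, and Lemma \ref{tan} is proved. \qed

\end{document}
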